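# Geodesic surfaces in hyperbolic 3-manifolds with bounded Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of totally geodesic surfaces in a non-arithmetic hyperbolic 3-manifold of finite volume in terms of its Heegaard genus alone. For fixed genus, we also bound their total area linearly in the volume. In particular, apart from the figure-8 knot, the number of totally geodesic surfaces in a hyperbolic knot complement is bounded in terms of the bridge number.

## 1. Introduction

In this paper hyperbolic 3-manifolds are complete and orientable. A totally geodesic surface is properly immersed and has finite area, but need not be compact, embedded or orientable. Two such surfaces are identified if they are covered by the same planes in $\mathbb H^3$.

Bader, Fisher, Miller and Stover [BFMS] proved that a non-arithmetic hyperbolic 3-manifold of finite volume contains only finitely many totally geodesic surfaces. Margulis and Mohammadi [MM] proved this independently for closed manifolds. Both proofs argue by contradiction inside one fixed manifold, and they do not say how the number of surfaces varies with the manifold.

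Bounds and exact counts are known for special classes. For hybrid manifolds, finiteness goes back to [FLMS], and Lindenstrauss and Mohammadi [LM] gave a bound involving the volume and the rate of mixing. Calegari [Cal] found an obstruction for fibered knots. Le and Palmer [LP1, LP2] proved uniqueness of the surface for infinitely many twist knots and for $7_4$ and $9_{35}$, and non-existence for 47 knots with at most nine crossings. These arguments for knots need hypotheses on the subfields of the trace field, and [LP2, Section 6] asks what can be done without them. Basilio, Lee and Malionek [BLM] gave an algorithm for closed embedded surfaces.

In the knot complements treated in [LP1, LP2] the count is always zero or one. We show that a bound of this kind holds in general and depends only on topology. For a cusped manifold, the Heegaard genus is the least genus of a splitting of the compact core into a handlebody and a compression body.

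**Theorem 1.1.** *For every $g$ there is a constant $C(g)$ with the following property. A non-arithmetic hyperbolic 3-manifold $M$ of finite volume and Heegaard genus at most $g$ contains at most $C(g)$ totally geodesic surfaces, and their total area is at most $C(g)\operatorname{vol}(M)$.*

There is no assumption on the volume, the injectivity radius or the trace field. Volume is unbounded already in genus two.

A knot exterior has genus one more than the tunnel number, and at most the bridge number. The figure-8 knot is the only arithmetic knot [Re]. Hence we obtain:

**Corollary 1.2.** *Let $J$ be a hyperbolic knot other than the figure-8 knot, with bridge number or tunnel number at most $b$. Then $S^3\setminus J$ contains at most $C(b+1)$ totally geodesic surfaces.*

Thus one constant serves for all hyperbolic two-bridge knots other than the figure-8 knot, and one for all hyperbolic pretzel knots with $m$ tangles other than the figure-8 knot. To our knowledge, no uniform bound was known even for two-bridge knots. Theorem 1.1 follows from a local statement.

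**Theorem 1.3.** *Let $M$ be as in Theorem 1.1, and let $p\in\mathbb H^3$ lie over the thick part of $M$. The number of planes that meet $B(p,1)$ and cover totally geodesic surfaces of $M$ is bounded in terms of $g$.*

### 1.1. Proof outline of Theorem 1.1 and Theorem 1.3

Suppose that Theorem 1.3 fails along a sequence $M_n$. The geometric limits of the sequence may have infinite volume and infinitely generated fundamental group. The proof has five steps.

- The genus bound forces every geometric limit to be recurrent.
- For suitable base points, the planes equidistribute in the limit.
- A superrigidity theorem then controls Galois conjugates of $\pi_1M_n$ at places that vary with $n$.
- By Breuillard's height gap, the limit covers an arithmetic orbifold, and $M_n$ contains isometric copies of large pieces of the limit.
- A second use of the genus bound shows that $M_n$ is arithmetic.

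Theorem 1.1 then follows by linear algebra.

Several ideas are borrowed. Deducing arithmeticity from superrigidity is the strategy of [BFMS, MM]. Our use of circles is close to [MM], and our treatment of boundary maps is in the spirit of [BF]. The shearing argument is Ratner's [Ra], in the form given by Einsiedler [Ei]. Random base points are used as in [AB]. Relations between Heegaard splittings and geometric width appear in [BCW, HM]. The cocycles of Section 7.2 are higher-degree versions of bending cocycles [JM].

### 1.2. Summary

The form of Theorem 1.1 is optimal in the following ways.

- Non-arithmeticity is needed, as the figure-8 knot shows.
- The bound must depend on $g$, since every positive number of surfaces occurs [LP1, Theorem 1.2].
- The area bound is linear at best. Take a closed non-arithmetic manifold containing a totally geodesic surface, and pass to a fibered cover [Ag2]. Its cyclic covers dual to the fiber have bounded genus, and their total area grows linearly with the volume.

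The proof uses compactness and gives no value for $C(g)$.

### 1.3. Outline of the paper

Section 2 fixes notation and states the results we quote. Sections 3 to 6 carry out the first four steps. Section 7 proves the main theorems, and Section 8 lists some questions.

## 2. Preliminaries

Let $G=\mathrm{PSL}_2(\mathbb C)$ and $H=\mathrm{PSL}_2(\mathbb R)$, so that $G/H$ is the space of oriented planes. Let $A=\{a_s\}$ and $U=\{u_s\}$ be the diagonal and upper unipotent subgroups of $H$. Let $V^\pm$ be the upper and lower unipotent subgroups of $G$. The letter $C$ denotes constants that may change from line to line.

### 2.1. Thin parts and the density of planes

Fix $\eta_0<1$ such that $2\eta_0$ is a Margulis constant. For a hyperbolic 3-manifold $N$ and $\eta\le\eta_0$, let $N_\eta$ be the set of points lying on no essential loop shorter than $\eta$. It is connected, and its complement consists of disjoint tubes and cusps. Two points of $N_\eta$ at distance at most $\rho$ are joined in $N_\eta$ by a path of length at most $C(\rho,\eta)$. Points of $N_{\eta_0}$ and their lifts are called *thick*.

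Define the *depth* $\tau$ to be zero on the thick part. In a cusp it is the distance to the thick part. In a tube of radius $R$ it is $\log\cosh R-\log\cosh r$, where $r$ is the distance to the core. Then $\tau$ is 1-Lipschitz, and every point $p$ is within $\tau(p)+1$ of the thick part.

Where $\tau>0$, the Hessian of $-\tau$ has eigenvalues $0,1,1$ or $\operatorname{sech}^2r,\tanh^2r,1$. So on every plane $P$,
$$\Delta_P\,\tau\le -1\qquad\text{where }\tau>0. \tag{2.1}$$

Now let $M=\Gamma\backslash\mathbb H^3$ have finite volume. Let $\mathcal P$ be the set of planes covering some finite collection of totally geodesic surfaces, and let $\alpha$ be the area measure of these surfaces on $M$. The *density* $D$ is the largest number of planes of $\mathcal P$ meeting a unit ball with thick center.

**Lemma 2.1.**

1. *A plane through $p$ contains a thick point within $\tau(p)+2$ of $p$.*
2. *If $p$ is thick, then at most $C(\rho)D$ planes of $\mathcal P$ meet $B(p,\rho)$, and $\alpha(B(p,\rho))\le C(\rho)D$. Some thick $p_0$ has $\alpha(B(p_0,2))\ge D/C$.*
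3. *If $\phi\ge0$ is Lipschitz, compactly supported and zero on the thick part, then $\int\phi\,d\alpha\le\int\langle\nabla\tau,\nabla\phi\rangle\,d\alpha$, with gradients taken along the surfaces.*

*Proof.* Suppose $\tau>0$ on a disc of radius $\rho$ about $p$ in a plane. By (2.1), its mean on the boundary circle is at most $\tau(p)-2\log\cosh(\rho/2)$. This gives (1).

By (1), a plane meeting $B(p,\rho)$ contains a thick point of $B(p,2\rho+2)$. Covering these points by unit balls gives the upper bounds in (2). The lower bound holds because the covering map has bounded multiplicity on a ball of radius 2 with thick center. Part (3) is (2.1) integrated by parts. ∎

### 2.2. Geometric limits

Let $\mathcal C_g$ be the class of hyperbolic 3-manifolds that are geometric limits of closed hyperbolic 3-manifolds of genus at most $g$. It is closed under geometric limits. By hyperbolic Dehn filling, it contains every finite-volume manifold of genus at most $g$. A sequence in $\mathcal C_g$ with base points of bounded depth has a convergent subsequence.

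If $\Gamma_n\to\Gamma$ geometrically, each $\gamma\in\Gamma$ is a limit of elements $\gamma_n\in\Gamma_n$, and $(\gamma\gamma')_n=\gamma_n\gamma'_n$ for large $n$.

### 2.3. Results from the literature

**Theorem 2.2** ([BCW, Theorem 2.3])**.** *A closed hyperbolic 3-manifold of Heegaard genus $g$ admits a degree one map from $\Sigma_g\times[0,1]$ that sends the two ends to graphs and each level to a piecewise smooth surface of area at most $\pi(4g-2)$.*

**Theorem 2.3** ([ES])**.** *In a closed orientable irreducible 3-manifold of Heegaard genus $g$, the number of disjoint, pairwise non-parallel, closed incompressible surfaces with first Betti number less than $b$ is bounded in terms of $g$ and $b$.*

**Theorem 2.4** ([Br, Corollary 1.7])**.** *There are $N_1$ and $\varepsilon_0>0$ with the following property. If a finite set $F\subset\mathrm{GL}_2(\overline{\mathbb Q})$ contains $1$ and generates a group that is not virtually solvable, then some element of $F^{N_1}$ has an eigenvalue of absolute logarithmic height greater than $\varepsilon_0$.*

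**Theorem 2.5** ([Ag1, CG, Can])**.** *A finitely generated, geometrically infinite subgroup of a torsion-free lattice in $G$ is a virtual fiber group. In particular, it has a finite index subgroup that is normal in a finite index subgroup of the lattice.*

## 3. Recurrence of geometric limits

Let $N\in\mathcal C_g$ and $r=\eta/100$. A *net graph* of $N_\eta$ has as vertex set a maximal $r$-separated subset $\mathcal V\subset N_\eta$, with an edge between vertices at distance at most $3r$. It is connected and has uniformly bounded degree.

For $I\subset\mathcal V$, let $\partial I$ be the set of edges with exactly one end in $I$. A linear order on $\mathcal V$ has *width at most $w$* if $|\partial I|\le w$ for every initial segment $I$. Then $|\partial I|\le 2w$ for every interval $I$.

**Lemma 3.1.** *A net graph of $N_\eta$ has an order of width at most $w=w(g,\eta)$.*

*Proof.* By a diagonal argument, it suffices to treat a finite induced subgraph, with vertex set $\mathcal V'$. The union of the balls $B(v,5r)$, $v\in\mathcal V'$, has a 2-bilipschitz embedding in a closed hyperbolic manifold of genus at most $g$. Take the map of Theorem 2.2 for this manifold, and pull back the set where its restriction to $\Sigma_g\times[0,t]$ has odd degree. The resulting sets $\Omega_t$ vary continuously in $L^1$, have bounded perimeter, and run from a null set to a conull set.

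Let $I(t)$ be the set of $v$ for which $\Omega_t$ fills at least half of $B(v,r/2)$. If $v$ is an end of an edge in $\partial I(t)$, then $\Omega_t$ and its complement both have definite volume in $B(v,4r)$. By the relative isoperimetric inequality, $\Omega_t$ has definite perimeter there. These balls have bounded overlap, so $|\partial I(t)|$ is bounded.

The same reasoning bounds the number of $v$ for which the filled proportion lies in $[1/3,2/3]$. So $I(t)$ and $I(t')$ differ by boundedly many vertices when $t$ and $t'$ are close. Changing one vertex at a time, we obtain sets $\emptyset=I_0,\dots,I_m=\mathcal V'$ with
$$|I_i\setminus I_{i-1}|\le1,\qquad |\partial I_i|\le w .$$

We make them nested by the argument of Bienstock and Seymour [BS]. Among such sequences of length $m$, minimize $\sum|\partial I_i|$ and then $\sum|I_i|$. We have $|\partial(I_{i-1}\cup I_i)|\ge|\partial I_i|$, since otherwise we could replace $I_i$ by the union. By submodularity, $|\partial(I_{i-1}\cap I_i)|\le|\partial I_{i-1}|$. So we may replace $I_{i-1}$ by the intersection, and minimality gives $I_{i-1}\subset I_i$. The nested sets define the order. ∎

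**Lemma 3.2.** *An order of finite width on a connected graph contains no copy of $\mathbb Q$.*

*Proof.* Let $I$ be an interval containing a copy of $\mathbb Q$. Since $\partial I$ is finite, the subgraph induced on $I$ has finitely many components, and one of them contains a copy of $\mathbb Q$. Join two points of this copy by a path in $I$. Between them there is an interval $I'$ that contains a copy of $\mathbb Q$ and no vertex of the path. Some edge of the path has one end below $I'$ and one above it.

Now repeat the argument in $I'$. After $w+1$ steps, $w+1$ distinct edges pass over one interval, which is impossible for an order of width $w$. ∎

We will turn subsets of $\mathcal V$ into functions. Choose a uniformly Lipschitz partition of unity $(\theta_v)$ on $N_\eta$ with $\theta_v$ supported in $B(v,1.4r)$, and put $\theta_I=\sum_{v\in I}\theta_v$. Away from the ends of the edges of $\partial I$, the function $\theta_I$ is locally constant with values $0$ and $1$.

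**Proposition 3.3.** *A connected graph of bounded degree with an order of finite width is recurrent. Brownian motion on every $N\in\mathcal C_g$ is recurrent.*

*Proof.* We first attach to each interval $I$ a function $f_I$ with values in $[0,1]$. These functions will be countably additive in $I$, have uniformly bounded Dirichlet energy, and satisfy $f_{\mathcal V}=1$. For a graph, take the indicator function of $I$.

For $N$, extend $\theta_I$ over the tubes and cusps by making it constant on the rays normal to their boundaries. In Fermi or horospherical coordinates, one sees that the total variation of the extension on a thin component is at most $\sqrt2\int|\nabla\theta_I|$, integrated over the boundary of that component. This boundary is convex, so it has bounded area in each ball $B(v,2r)$. The extension therefore has total variation at most $Cw$ on $N$. Let $f_I$ be its convolution with a fixed smooth radial probability kernel of compact support. Then
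$$\|\nabla f_I\|_2^2\le\|\nabla f_I\|_\infty\|\nabla f_I\|_1\le Cw .$$
When $I$ is a single vertex, $f_I$ is also square integrable.

Suppose that the graph or manifold is transient. Then the completion $\mathcal H$ of the compactly supported functions in the energy norm is a space of locally square integrable functions, and $1\notin\mathcal H$. Call an interval $I$ *null* if $f_J\in\mathcal H$ for every subinterval $J\subset I$.

Single vertices are null. If two null intervals overlap or are adjacent, their union is null. Increasing unions of null intervals are null, by weak compactness and the energy bound. So the maximal null intervals partition $\mathcal V$, and no two are adjacent. If there were more than one, they would be densely ordered, contrary to Lemma 3.2. Thus $\mathcal V$ is null and $1\in\mathcal H$, a contradiction. ∎

For $E\subset G$ and $x\in G$, put $\operatorname{Ret}_E(x)=\{\gamma\in\Gamma: xA\cap\gamma E\ne\emptyset\}$.

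**Corollary 3.4.** *Let $\Gamma\backslash\mathbb H^3\in\mathcal C_g$.*

1. *The limit set of $\Gamma$ is $S^2$.*
2. *The action of $A$ on $\Gamma\backslash G$ is conservative and ergodic.*
3. *If $E$ is compact of positive measure, then $\operatorname{Ret}_E(x)\cap\operatorname{Ret}_E(xv)\neq\emptyset$ for almost every $(x,v)\in G\times V^\pm$.*

*Proof.* Recurrence implies that the geodesic flow is conservative [Su]. This gives (1) and the conservativity of $A$.

Let $E$ be measurable, $V=V^\pm$ and $\varepsilon>0$. Let $E_\rho$ be the set of $x\in E$ such that, in every ball of radius at most $\rho$ about $1\in V$, all but a proportion $\varepsilon$ of the $v$ satisfy $xv\in E$. By the Lebesgue density theorem, the sets $E_\rho$ exhaust almost all of $E$.

Suppose $xa_s\in\gamma E_\rho$ for a sequence of pairs $(s,\gamma)$ along which $a_{-s}va_s\to1$ for $v\in V$. Fix any ball about $1\in V$. For large $|s|$, all but a proportion $\varepsilon$ of the $v$ in this ball satisfy $xva_s\in\gamma E$.

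If $E$ is invariant under $\Gamma$ and $A$, this applies to almost every $x\in E$ by conservativity. Hence $E$ is invariant under $V^\pm$, and so under $G$. This proves ergodicity. The argument then applies to almost every $x\in G$ and any $E$ of positive measure, which gives (3). ∎

## 4. Equidistribution of planes

Let $M_n=\Gamma_n\backslash\mathbb H^3$ have finite volume and genus at most $g$. Let $\mathcal P_n$ be as in Section 2.1, with density $D_n$. Let $\nu_n$ be the counting measure on $G/H$ of the planes of $\mathcal P_n$, taken with both orientations.

**Proposition 4.1.** *Suppose $D_n\to\infty$. After passing to a subsequence and conjugating, $\Gamma_n$ converges to a group $\Gamma$ with $\Gamma\backslash\mathbb H^3\in\mathcal C_g$, and $c_n\nu_n$ converges to a nonzero $G$-invariant measure for some constants $c_n>0$.*

### 4.1. Slowly varying weights

Write $\operatorname{osc}_R\Phi(p)=\sup_{d(p,q)\le R}|\Phi(p)-\Phi(q)|$.

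**Lemma 4.2.** *Given $g,R,\varepsilon$, there is $R'$ with the following property. For every finite-volume $M$ of genus at most $g$ and every $\mathcal P$, there is $\Phi:M\to[0,1]$, supported in a ball of radius $R'$, such that*
$$\int\Phi\,d\alpha\ge D/C,\qquad \int\tau\Phi\,d\alpha\le4\int\Phi\,d\alpha,\qquad \int\operatorname{osc}_R\Phi\,d\alpha\le\varepsilon\int\Phi\,d\alpha .$$

*Proof.* Take $p_0$ from Lemma 2.1, and let $v_0$ be a nearest vertex in a net graph of the thick part. Rooted graphs of bounded degree and width form a compact family, and all are recurrent. So for each $\mathcal E>0$ there is $\varphi:\mathcal V\to[0,1]$ with $\varphi(v_0)=1$ and energy at most $\mathcal E$, supported in a ball whose radius depends only on $g$ and $\mathcal E$.

Choose $T$ large in terms of $R$ and $\varepsilon$, and put $\rho=T+R+4$. On $Y=\{\tau\le T+R+1\}$ define
$$f(p)=\frac{\sum_v(\rho-d(p,v))^+\varphi(v)}{\sum_v(\rho-d(p,v))^+},\qquad e(p)=|\nabla f(p)|+\sup_{q\in Y,\ d(p,q)\le R}|f(p)-f(q)| .$$
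Vertices at bounded distance in $M$ are at bounded distance in the graph. So Lemma 2.1(2) gives $\int_Ye^2d\alpha\le C(T,R)D\mathcal E$. For small $\mathcal E$ we also have $f\ge1/2$ on $B(p_0,2)$.

Let $\chi$ be the function of $\tau$ that equals $1$ up to $T+R$ and decreases linearly to $0$ at $T+R+1$. Put $Z=\int\chi^2f^2d\alpha$. Then $Z\ge D/C$, and $\int_Ye^2d\alpha\le\kappa Z$, where $\kappa$ can be made as small as we like after $T$ is fixed. Lemma 2.1(3) with $\phi=\tau\chi^2f^2$ gives
$$\int\tau\chi^2f^2d\alpha\le Z+2(T+R+1)\sqrt\kappa\,Z\le2Z .$$
Hence the region $\tau>T-R$ contributes at most $2Z/(T-R)$ to $Z$.

Let $\Phi$ equal $f^2$ where $\tau\le T$, and zero elsewhere. Then $\int\Phi\,d\alpha\ge Z/2$, which gives the first two inequalities. The oscillation of $\Phi$ is at most $e(2f+e)$ where $\tau\le T-R$, at most $(f+e)^2$ where $T-R<\tau\le T+R$, and zero elsewhere. Its integral is therefore at most $\big(2\sqrt\kappa+3\kappa+4/(T-R)\big)Z$. ∎

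### 4.2. Proof of Proposition 4.1

We identify measures on $G/H$ with right $H$-invariant measures on $G$. Let $\Omega$ be the Polish space of nonzero Radon measures of this kind, modulo scaling. The group $G$ acts on it by $[m]y=[y^{-1}m]$.

**Step 1: a random limit measure.** Let $\mu_n$ be the $H$-invariant measure on $\Gamma_n\backslash G$ induced by $\nu_n$. It projects to a multiple of the area measure on $M_n$. For $x\in\Gamma_n\backslash G$, put $m_x=x^{-1}\nu_n$. Unfolding to $\Gamma_n\backslash(G\times G)$ and exchanging the factors gives
$$\iint F(x,y)\,dm_x(y)\,d\mu_n(x)=\iint F(xy,y^{-1})\,dm_x(y)\,d\mu_n(x). \tag{4.1}$$

Fix $\psi\in C_c(G)$ with $\psi\ge0$ and $\psi(1)>0$. Write $\Psi(m)=\int\psi\,dm$ and $\Psi(x)=\Psi(m_x)$. Covering a compact set $E$ by small translates of a neighborhood of $1$ shows that, for every $m$,
$$\int_E\frac{dm(y)}{\Psi(y^{-1}m)}\le C(E). \tag{4.2}$$

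Take $\Phi_n$ from Lemma 4.2, with $R_n\to\infty$ and $\varepsilon_n\to0$ slowly compared with $D_n$. Let $p_n$ be the probability measure proportional to $\Phi_n\mu_n$. It has four properties.

- It is asymptotically $H$-invariant in total variation.
- The depth has mean at most $4$.
- For compact $E$, the mean of $m_x(E)/\Psi(x)$ is bounded in $n$. This follows from (4.1), (4.2) and the oscillation bound.
- $\Psi(x)\to\infty$ in probability. Indeed, the frames over the support of $\Phi_n$ are covered by $C(R_n')$ small sets. Any of these containing a point with $\Psi\le L$ has $\mu_n$-measure at most $CL$, while $\int\Phi_nd\mu_n\ge D_n/C$.

So the laws of $(\tau(x),[m_x])$ are tight, and we pass to a limit. Its marginal $\mathbb P$ on $\Omega$ is $H$-invariant, and $\Psi(m)>0$ almost surely. By (4.1), (4.2) and the oscillation bound, the measure
$$\frac{dm(y)\,d\mathbb P([m])}{\Psi(m)+\Psi(y^{-1}m)}$$
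on $\Omega\times G$ is invariant under $(\omega,y)\mapsto(\omega y,y^{-1})$. Consequently, for a Borel set $E\subset\Omega$,
$$\mathbb P(E)=0\iff m\{y:\omega y\in E\}=0\ \text{ for almost every }\omega=[m]. \tag{4.3}$$

**Step 2: almost surely $m(H)=0$.** Let $\mathfrak r=i\,\mathfrak{sl}_2(\mathbb R)$. Cosets near $H$ are written uniquely as $\exp(r)H$ with $r\in\mathfrak r$ small. Let $N(x,\delta)$ count the cosets in the support of $m_x$ with $0<|r|<\delta$.

Suppose the claim fails. The coset $H$ contributes a bounded amount to $m_x$ near $1$, while $\Psi(x)\to\infty$. So there are $\varepsilon>0$ and $\delta_n\to0$ such that $N(x,\delta_n)\ge\varepsilon\Psi(x)$ with probability at least $\varepsilon$.

For fixed small $\delta$, the ratio $N(x,\delta)/\Psi(x)$ is tight. By the pigeonhole principle applied to the scales between $\delta_n$ and $\sqrt{\delta_n}$, we may enlarge $\delta_n$ and find $L_n\to\infty$ so that
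$$\frac{N(x,L_n\delta_n)-N(x,\delta_n/L_n)}{\Psi(x)}\to0\quad\text{in probability}. \tag{4.4}$$

Let $\beta_x$ be the counting measure on the projective plane $\mathbf P(\mathfrak r)$ of the directions of those $r$ with $0<|r|<\delta_n$. Pass to a limit in law of the pairs $(m_x,\beta_x)$, modulo common scaling. Replacing $x$ by $xh$ replaces each $r$ by $\operatorname{Ad}(h^{-1})r$. So by (4.4) the limit law is $H$-invariant.

Moreover $\beta\ne0$ with positive probability. Averaging $\beta/|\beta|$ over this event gives an $H$-invariant probability measure on $\mathbf P(\mathfrak r)$. There is no such measure, so the claim holds.

**Step 3: $\mathbb P$ is $G$-invariant.** Let $\mathbb P_\omega$ be the $U$-ergodic component of $\omega$. By the Mautner phenomenon, both $\mathbb P_\omega$ and the map $\omega\mapsto\mathbb P_\omega$ are $H$-invariant on an invariant conull set. We choose three subsets of it.

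- $K$ is a compact set of $U$-generic points on which $\omega\mapsto\mathbb P_\omega$ is continuous.
- $L\subset K$ consists of the points for which every orbit segment $\{\omega u_s:0\le s\le T\}$ spends at least 99% of its time in $K$.
- $L'$ consists of the $\omega$ such that $\omega h\in L$ for at least 90% of the $h$ in a fixed small ball about $1\in H$.

By Lusin's theorem, the maximal inequality and the density theorem, $\mathbb P(L')$ can be made arbitrarily close to $1$.

Let $O$ be a neighborhood of $1\in G$, and let $E$ be the set of $\omega=[m]\in L'$ with $m\{y\in O:\omega y\in L'\}=0$. For any $\omega=[m]$, the set $\{y:\omega y\in E\}$ is $m$-null. To see this, cover $G$ by countably many sets $O_i$ with $O_i^{-1}O_i\subset O$. Hence $\mathbb P(E)=0$ by (4.3). Together with Step 2, this shows that for almost every $\omega\in L'$ there are $y_j\to1$ with $y_j\notin H$ and $\omega y_j\in L'$.

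Fix such an $\omega$. By the definition of $L'$, for large $j$ there are bounded $h_j\in H$ and nonzero $r_j\to0$ in $\mathfrak r$ such that
$$\omega_j=\omega h_j\in L,\qquad \omega_j'=\omega_j\exp(r_j)\in L .$$
There is a positive measure set of choices for $h_j$, so we may assume that $r_j$ is not fixed by $U$. We have $\mathbb P_{\omega_j}=\mathbb P_\omega$, and $\mathbb P_{\omega_j'}\to\mathbb P_\omega$ by continuity on $K$.

At time $s$, the two $U$-orbits differ by $\exp(\operatorname{Ad}(u_{-s})r_j)$. Let $T_j\to\infty$ be the first time at which $|\operatorname{Ad}(u_{-s})r_j|=1$. Along a subsequence, the maps $s\mapsto\operatorname{Ad}(u_{-sT_j})r_j$ on $[0,1]$ converge to a nonzero polynomial of degree at most two, with values in the line fixed by $U$. Choose $s_j\in[0,1]$ at distance at least $1/10$ from its roots, with both $\omega_ju_{s_jT_j}$ and $\omega_j'u_{s_jT_j}$ in $K$.

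In the limit we obtain $\omega'$ and $\omega'v$ in $K$, where $v\in V^+\setminus U$. Both points are generic for $\mathbb P_\omega$. Since $v$ commutes with $U$, it preserves $\mathbb P_\omega$. Finally, $v$ and $H$ generate a dense subgroup of $G$.

**Step 4: conclusion.** Let $E\subset\Omega$ be the set of classes of measures with infinite density at $1$ with respect to Haar measure. For any $\omega=[m]$, the set $\{y:\omega y\in E\}$ is Haar null and carries the singular part of $m$. By Step 3 and Fubini's theorem, $\mathbb P(E)=0$. By (4.3), almost every $m$ is absolutely continuous.

We can therefore choose frames $x_n$ of bounded depth such that $[m_{x_n}]$ converges to an absolutely continuous class $[m]$. Conjugate $\Gamma_n$ by $x_n$ and pass to a geometric limit $\Gamma$. The density of $m$ is invariant under $\Gamma$ on the left and $A$ on the right. It is constant by Corollary 3.4. ∎

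## 5. Superrigidity in the limit

In Sections 5 and 6 we assume the conclusion of Proposition 4.1, and we replace all Kleinian groups by their preimages in $\mathrm{SL}_2(\mathbb C)$. Fix a non-principal ultrafilter $\mathcal U$. Limits, bounds and the phrase "for most $n$" refer to $\mathcal U$.

Let $\Gamma^{(2)}$ be the subgroup generated by squares. Since the limit set is $S^2$, we can choose loxodromic $a,b\in\Gamma$ without a common fixed point, and $c\in\Gamma^{(2)}$ with non-real trace. Let $\rho_{1,n}$ be a conjugate of the inclusion of $\Gamma_n$ of the form
$$\rho_{1,n}(a_n)=\begin{pmatrix}\lambda&1\\0&\lambda^{-1}\end{pmatrix},\qquad \rho_{1,n}(b_n)=\begin{pmatrix}\mu&0\\ z&\mu^{-1}\end{pmatrix}.$$
All its entries are algebraic, because the traces of a lattice are algebraic. Let $\rho_{2,n}$ be its complex conjugate. Put
$$d_n=(\operatorname{tr}[a_n,b_n]-2)(\operatorname{tr}[a_n^2,b_n^2]-2),\qquad \delta_n=d_n\,\overline{d_n}\,\big(\operatorname{tr}c_n-\overline{\operatorname{tr}c_n}\big).$$
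Then $\delta_n\neq0$ for large $n$.

Let $|\cdot|_n$ be absolute values on $\overline{\mathbb Q}$, each either non-archimedean or equal to $|\sigma_n(\cdot)|$ for an embedding $\sigma_n$ into $\mathbb C$. For $\gamma\in\Gamma$, $i\in\{1,2\}$ and $m\ge1$, consider the sequence of $m$-th powers of the $|\cdot|_n$-spectral radii of $\rho_{i,n}(\gamma_n)$. Let $\mathcal T$ be the countable set of these sequences. It is totally ordered along $\mathcal U$.

**Proposition 5.1.** *Suppose that $t\ge2$ and $|\delta_n|_n\ge1/t$ for some $t\in\mathcal T$. Then $|\cdot|_n$ is archimedean for most $n$, and every element of $\mathcal T$ is bounded. Moreover, either $\sigma_n(\operatorname{tr}\gamma_n)\to\operatorname{tr}\gamma$ for all $\gamma\in\Gamma^{(2)}$, or $\sigma_n(\operatorname{tr}\gamma_n)\to\overline{\operatorname{tr}\gamma}$ for all $\gamma\in\Gamma^{(2)}$.*

### 5.1. The limit field

Let $\mathcal O$ be the ring of sequences in $\overline{\mathbb Q}$ of absolute value at most $t$ for some $t\in\mathcal T$. Let $\mathfrak m$ be the ideal of those of absolute value at most $1/t$ for all $t\in\mathcal T$. Then $k=\mathcal O/\mathfrak m$ is a field. The balls of radius $1/t$ make it a metrizable topological field, which is complete by a diagonal argument.

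If the absolute values are archimedean and every $t$ is bounded, then $k=\mathbb C$. Otherwise $k$ has a basis of open subgroups at $0$, so it is totally disconnected. A set is called *bounded* if its elements have norm at most some fixed $t\in\mathcal T$.

All traces lie in $\mathcal O$, and so do the entries of the images of $a_n$ and $b_n$. The trace form on the basis $1,a_n,b_n,a_nb_n$ has determinant $\pm(\operatorname{tr}[a_n,b_n]-2)^2$, which is a unit by hypothesis. So all entries lie in $\mathcal O$, and we obtain representations
$$\rho_1,\rho_2:\Gamma\to\mathrm{SL}_2(k).$$
Since $\delta_n$ is a unit, neither representation preserves a set of one or two points of $\mathbf P^1(k)$, and they are not projectively conjugate. By the definition of $\mathcal T$, at least one of them is unbounded.

Let $K_0$ be the countable field generated by the entries of $\rho_1$ and $\rho_2$. Let $k_0$ be its closure in $k$, and put $Z=\mathbf P^1(k_0)$.

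### 5.2. Boundary maps

Let $\rho$ be one of $\rho_1,\rho_2$, and assume that it is unbounded.

**Lemma 5.2.** *If $E\subset G$ is compact of positive measure, then $\rho(\operatorname{Ret}_E(x))$ is unbounded for almost every $x$.*

*Proof.* Otherwise, by ergodicity, there is one $t$ such that $\|\rho(\gamma^{-1}\gamma')\|\le t$ for almost every $x$ and all $\gamma,\gamma'\in\operatorname{Ret}_E(x)$. Multiplication identifies $V^+\times V^-\times V^+$ with a conull open subset of $G$. Applying Corollary 3.4(3) three times, we find a single bounded set containing $\rho(\operatorname{Ret}_E(x))$ for almost every $x$. As $\operatorname{Ret}_E(\gamma x)=\gamma\operatorname{Ret}_E(x)$, the group $\rho(\Gamma)$ is bounded, a contradiction. ∎

The space $\mathbf P^1(k)$ need not be compact, so we compactify it. Let $d_n$ now denote the chordal metric of $|\cdot|_n$. For $z\in\mathbf P^1(K_0)$ and $t\in\mathcal T$, put
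$$\varphi_{z,t}(y)=\lim\ \min\{1,\ (2-t_n\,d_n(y_n,z_n))^+\}.$$
These functions and their $\rho(\Gamma)$-translates map $\mathbf P^1(k)$ to a countable product of intervals. The closure $\mathcal Y$ of the image is a compact metrizable $\Gamma$-space.

Suppose $y\in\mathcal Y$, and for every $t$ there is $z_t$ with $\varphi_{z_t,t}(y)>0$. Then the $z_t$ converge to a point of $Z$, and this point is the only preimage of $y$ in $\mathbf P^1(k)$. In this way $Z$ is a Borel subset of $\mathcal Y$.

For $\zeta\in\operatorname{Prob}(\mathcal Y)$, put $q_t(\zeta)=\sup_z\int\varphi_{z,t}\,d\zeta$. As $t$ increases through $\mathcal T$, the contribution of $\mathcal Y\setminus Z$ tends to zero. Hence $q_t(\zeta)$ converges to the largest mass $q(\zeta)$ of an atom of $\zeta$ in $Z$.

Suppose $\|\rho(\gamma)\|\ge Ct$, for a suitable absolute constant $C$. Let $z^+$ be the line spanned by the largest column of $\rho(\gamma)$, and $z^-$ the kernel of its largest row. A direct computation shows that $\rho(\gamma)$ maps the complement of the $1/t$-ball about $z^-$ into the $1/t$-ball about $z^+$. So $\varphi_{z^-,t}+\varphi_{z^+,t}\circ\rho(\gamma)\ge1$ on $\mathcal Y$, and
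$$q_t(\zeta)+q_t(\rho(\gamma)\zeta)\ge1 . \tag{5.1}$$

**Lemma 5.3.** *There is a measurable equivariant map $\xi:S^2\to Z$, with $\xi(p)\ne\xi(p')$ for almost all pairs, that has the following property. Every measurable, $\Gamma$-equivariant, right $AU$-invariant map $\zeta:G\to\operatorname{Prob}(\mathcal Y)$ is almost everywhere the point mass at $\xi(x\infty)$.*

*Proof.* First let $\zeta$ be equivariant and only $A$-invariant. By ergodicity, $q(\zeta(x))$ is a constant $q$. Given $\varepsilon>0$, choose $t$ and a compact set $E$ of positive measure on which $q_t(\zeta(x))\le q+\varepsilon$. By Lemma 5.2, there are $x,x'\in E$ and $\gamma$ with $\zeta(x)=\rho(\gamma)\zeta(x')$ and $\|\rho(\gamma)\|\ge Ct$. Then (5.1) gives $q\ge1/2$.

Such maps $\zeta$ exist, and can even be chosen invariant under the upper triangular subgroup of $G$, since that subgroup is amenable [Zi, Section 4.3]. Their largest atoms form equivariant $A$-invariant families of finite subsets of $Z$. Applying $q\ge1/2$ to uniform measures shows that any such family has at most two points. So there is a largest family $\mathfrak E(x)$, containing all the others.

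Every equivariant $A$-invariant $\zeta$ is supported on $\mathfrak E$. Otherwise its normalized restriction to the complement would have an atom in $Z\setminus\mathfrak E$.

By maximality, $\mathfrak E$ is invariant under the normalizer of $A$. This normalizer and $U$ generate $G$. So $\mathfrak E$ is not $U$-invariant, as otherwise it would be a constant $\rho(\Gamma)$-invariant set.

Now let $\zeta$ be $AU$-invariant. Its support is a proper subset of $\mathfrak E$. Hence $|\mathfrak E|=2$, and $\zeta$ is the point mass at a section $\xi$ of $\mathfrak E$. By ergodicity, $\mathfrak E$ has exactly two equivariant $A$-invariant sections. The other one is not $U$-invariant, so $\xi$ does not depend on $\zeta$. In particular, $\xi$ is invariant under the upper triangular subgroup, and so is a function of $x\infty$.

Finally, the set where $\xi(x\infty)=\xi(x0)$ is null or conull, by ergodicity. If it were conull, $\xi$ would be constant and $\rho(\Gamma)$ would fix a point. ∎

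### 5.3. Proof of Proposition 5.1

For $P\in\mathcal P_n$, the stabilizer in $\Gamma_n$ of the oriented plane $P$ is irreducible and has real traces. So there is a unique $J_P\in\mathrm{PGL}_2(\overline{\mathbb Q})$ conjugating $\rho_{1,n}$ to $\rho_{2,n}$ on this stabilizer. Uniqueness gives
$$J_{\gamma P}=\rho_{2,n}(\gamma)\,J_P\,\rho_{1,n}(\gamma)^{-1}\qquad(\gamma\in\Gamma_n). \tag{5.2}$$

Let $\mathcal P^*$ be the part of the ultraproduct of the sets of oriented planes $\mathcal P_n$ that consists of sequences converging in $G/H$. Give it the ultraproduct measure [Lo] of the $c_n\nu_n$. The group $\Gamma$ preserves this measure, and the limit map pushes it to the invariant measure on $G/H$. Put
$$W=\{(P,x)\in\mathcal P^*\times G:\ xH=\lim P\},$$
with Haar measure on the fibers over $\mathcal P^*$. Then $\Gamma$ and $H$ act on $W$ preserving the measure, and the projection to $G$ gives Haar measure.

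A measurable map $W\to\mathcal Y$ has a conditional law given $x\in G$. Applying Lemma 5.3 to this law gives the following.

$(*)$ *If $\rho_i$ is unbounded, with boundary map $\xi_i$, then every measurable, $\rho_i$-equivariant, $AU$-invariant map $W\to\mathbf P^1(k)$ equals $\xi_i(x\infty)$ almost everywhere.*

The same holds on any positive measure subset of $W$ invariant under $\Gamma$ and $H$. Indeed, the conditional probability of such a subset is constant, by ergodicity.

After scaling its largest entry to $1$, the sequence $J_{P_n}$ defines a nonzero projective matrix $J_P$ over $k$. The situation is symmetric in $\rho_1$ and $\rho_2$, so assume that $\rho_1$ is unbounded.

**Step 1: $J_P$ is invertible almost everywhere.** On the set where it is singular, its kernel is $\rho_1$-equivariant by (5.2), and it is $H$-invariant. If this set had positive measure, then by $(*)$ the function $\xi_1(x\infty)$ would be $H$-invariant. It would then be constant, which is false.

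**Step 2: $\rho_2$ is unbounded.** By Step 1, there are $t$, $\varepsilon>0$ and a compact set $E\subset G$ of positive measure with the following property. Given $x\in E$, the event $\|J_P\|\,\|J_P^{-1}\|\le t$ has conditional probability at least $\varepsilon$.

So for almost every $x$ and each $\gamma\in\operatorname{Ret}_E(x)$, the same bound holds for $J_{\gamma^{-1}P}$ with conditional probability at least $\varepsilon$. Among more than $1/\varepsilon$ elements of $\operatorname{Ret}_E(x)$, there are two, $\gamma$ and $\gamma'$, for which these events intersect. By (5.2), projectively,
$$\rho_1(\gamma^{-1}\gamma')=J_{\gamma^{-1}P}^{-1}\ \rho_2(\gamma^{-1}\gamma')\ J_{\gamma'^{-1}P}.$$
If $\rho_2$ were bounded, the left side would satisfy a fixed bound. But Lemma 5.2 provides arbitrarily many elements of $\operatorname{Ret}_E(x)$ no two of which satisfy that bound.

**Step 3: circles.** The map $(P,x)\mapsto J_P\,\xi_1(x\infty)$ is $\rho_2$-equivariant and $AU$-invariant. It is measurable, as one sees by approximating $\xi_1$ by maps with values in $\mathbf P^1(K_0)$. By $(*)$, it equals $\xi_2(x\infty)$. Thus, on almost every circle, $\xi_1$ and $\xi_2$ differ almost everywhere by a Möbius transformation over $k$.

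Normalize the cross-ratio by $[0,\infty,1,z]=z$. For $x\in G$ and $z\in\mathbb C^*$, put
$$X_i(x,z)=[\xi_i(x0),\xi_i(x\infty),\xi_i(x1),\xi_i(xz)],\qquad f=X_2/X_1 .$$
Then $f$ is $\Gamma$-invariant, and $f(x,s)=1$ for almost every $x$ and almost every real $s$. If $D_z\in G$ denotes multiplication by $z$, the cocycle identity for cross-ratios gives
$$f(x,zz')=f(x,z)\,f(xD_z,z').$$
This holds almost everywhere, also when $z$ or $z'$ is restricted to be real.

Expanding $f(x,sz)$ in both orders gives $f(xD_s,z)=f(x,z)$ for almost every real $s$. By ergodicity, $f(x,z)=f(z)$ does not depend on $x$. It is almost everywhere multiplicative, so it agrees almost everywhere with a continuous homomorphism $\mathbb C^*\to k_0^*$ [Zi, Appendix B].

**Step 4: conclusion.** If $f$ were trivial, $\xi_1$ and $\xi_2$ would have the same cross-ratios. They would then differ by one Möbius transformation, and $\rho_1$ and $\rho_2$ would be projectively conjugate. So $f$ is nontrivial. Hence $k$ is not totally disconnected, which means that $k=\mathbb C$.

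Exchanging the first and third points of a quadruple gives a second equation:
$$X_2=f(z)X_1,\qquad 1-X_2=f(1-z)(1-X_1).$$
For almost every $z$ we have $f(z)\ne f(1-z)$. So $X_1$ and $X_2$ are functions of $z$ alone.

It follows that, for each $y\in G$, the maps $\xi_i\circ y$ and $\xi_i$ have the same cross-ratios. Thus $\xi_i\circ y=\pi_i(y)\,\xi_i$, where $\pi_i:G\to\mathrm{PGL}_2(\mathbb C)$ is a measurable, hence continuous, homomorphism that extends $\rho_i$ projectively. Up to conjugacy, $\pi_i$ is the identity or complex conjugation. The sign ambiguity in the traces is a character of $\Gamma$, so it vanishes on $\Gamma^{(2)}$. ∎

## 6. Heights and arithmeticity

**Proposition 6.1.** *For every $\gamma\in\Gamma$, we have $\operatorname{tr}\gamma_n=\operatorname{tr}\gamma$ for most $n$. The group $\Gamma^{(2)}$ lies in an order of a quaternion algebra that defines an arithmetic Kleinian group, and $\Gamma$ lies in an arithmetic lattice $\Lambda$.*

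*Proof.* Apply Theorem 2.4 to $\{1,a_n^{\pm1},b_n^{\pm1}\}$. There are finitely many words of length $N_1$, so for some $e\in\Gamma$ the element $e_n$ has an eigenvalue of height greater than $\varepsilon_0$ for most $n$.

Let $F\subset\Gamma$ be a finite set containing $a,b,ab,c,e$. Let $L_n$ be a number field containing the eigenvalues of $\rho_{i,n}(\gamma_n)$ for $\gamma\in F$ and $i=1,2$. For a place $v$ of $L_n$, let $w_v$ be its local degree divided by $[L_n:\mathbb Q]$, and let $\ell_v\ge0$ be the largest value of $\log|\lambda|_v$ over these eigenvalues. Put
$$h_n=\sum_vw_v\ell_v\ge\varepsilon_0 .$$
The number $\delta_n$ is a fixed integer polynomial in these eigenvalues. By the product formula,
$$\sum_vw_v\log^+|\delta_n^{-1}|_v=h(\delta_n)\le C_1h_n ,$$
where $h$ is the Weil height and $C_1$ does not depend on $n$.

Call $v$ *good* if $\ell_v>0$, if $\log^+|\delta_n^{-1}|_v\le4C_1\ell_v$, and if $\ell_v\ge h_n/4$ when $v$ is archimedean. The places failing the second condition contribute at most $h_n/4$ to $h_n$, and so do those failing the third. The good places therefore contribute at least $h_n/2$.

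Any sequence of good places, extended to $\overline{\mathbb Q}$, satisfies the hypotheses of Proposition 5.1. Here a non-archimedean absolute value is first raised to a suitable power. Since this holds for every such sequence, the conclusions hold uniformly over the good places. So for most $n$, all good places are archimedean and satisfy $\ell_v\le L$, for a constant $L$. We draw two consequences.

- We have $h_n\le4L$. As $F$ was arbitrary, $h(\operatorname{tr}\gamma_n)$ is bounded for each $\gamma\in\Gamma$.
- The good places have total weight at least $\kappa=\varepsilon_0/2L$. We now fix $F$, and with it $\kappa$.

Let $\gamma\in\Gamma^{(2)}$. By Proposition 5.1, a proportion at least $\kappa$ of the conjugates of $\operatorname{tr}\gamma_n$ lie within $o(1)$ of $\operatorname{tr}\gamma$ or $\overline{\operatorname{tr}\gamma}$. On the other hand, the average of $\log^+|z-z'|^{-1}$ over pairs of distinct conjugates $z,z'$ is at most $2h(\operatorname{tr}\gamma_n)+\log2$. Hence the degree of $\operatorname{tr}\gamma_n$ is bounded. By Northcott's theorem, $\operatorname{tr}\gamma_n$ takes a single value for most $n$, and this value is its limit $\operatorname{tr}\gamma$. The statement for arbitrary $\gamma\in\Gamma$ follows by considering $\gamma^2$.

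Let $K'$ be generated by finitely many traces of $\Gamma^{(2)}$. For most $n$, every good embedding restricts on $K'$ to the identity or to complex conjugation. So $[K':\mathbb Q]\le2/\kappa$. Therefore $K=\mathbb Q(\operatorname{tr}\Gamma^{(2)})$ is a number field, and it is not real.

Now take any place of $\overline{\mathbb Q}$ at which some element of $\Gamma$ has an eigenvalue of absolute value greater than $1$. Proposition 5.1 applies to the constant sequence, since $\delta_n$ is constant for most $n$. So the place is archimedean and induces the given complex place of $K$.

Thus all traces of $\Gamma^{(2)}$ are algebraic integers, and every other embedding of $K$ sends them into $[-2,2]$. It follows that $K$ has exactly one complex place, and that the quaternion algebra spanned by $\Gamma^{(2)}$ ramifies at every real place. As in the proof of [MR, Theorem 8.3.2], the span of $\Gamma^{(2)}$ over the integers of $K$ is an order. Its normalizer is an arithmetic lattice $\Lambda$ containing $\Gamma$. ∎

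## 7. Proofs of the main theorems

### 7.1. The density bound

Keep the notation of Proposition 6.1, regard the groups as subgroups of $G$ again, and put $N=\Gamma\backslash\mathbb H^3$. Choose $\eta\le\eta_0$ smaller than the translation length of every loxodromic element of $\Lambda$. Then $N\setminus N_\eta$ consists of cusps.

**Lemma 7.1.** *Suppose $N$ has infinite volume. Then there are a finitely generated group $\Pi<\Lambda$ and a compact orientable surface $F\subset\Pi\backslash\mathbb H^3$, with $\pi_1F=\Pi$ and $\chi(F)<0$, that have the following property. There are covering maps $\Pi\backslash\mathbb H^3\to N$ that embed $F$ properly in $N_\eta$, with images leaving every compact set.*

*Proof.* A net graph of $N_\eta$ is infinite. Order it by Lemma 3.1. Reversing the order if necessary, we find an increasing sequence $v_1<v_2<\cdots$. Let $I_j$ be the set of $v$ with $v_j\le v\le v_i$ for some $i$. These intervals are infinite, they decrease, and their intersection is empty.

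Outside at most $4w$ unit balls, $\theta_{I_j}$ is locally constant with values $0$ and $1$. These balls leave every compact set as $j\to\infty$, and both values are taken at points whose distance from the balls tends to infinity. Pass to a subsequence along which the balls form clusters of bounded diameter whose mutual distances tend to infinity. Let $R_j\to\infty$ slowly.

Follow a path in $N_\eta$ from a distant point with value $0$ to a distant point with value $1$. For a vertex $p_j$ in one of the clusters, the path enters $B(p_j,R_j)$ with value $0$ and next leaves it with value $1$. So $\theta_{I_j}$ takes both values on every sphere about $p_j$ with radius between a fixed constant and $R_j$.

The points $p_j$ project to a compact part of $\Lambda\backslash\mathbb H^3$. Otherwise $(N,p_j)$ would have a limit with elementary fundamental group, contrary to Corollary 3.4(1). After conjugating by elements of $\Lambda$ and passing to a subsequence, we may assume that $(N,p_j)$ converges to $N'=\Gamma'\backslash\mathbb H^3$ with $\Gamma'<\Lambda$. Since $\Lambda$ is discrete, the groups agree with $\Gamma'$ on larger and larger finite subsets of $\Lambda$. In particular, larger and larger balls in $N'$ are isometric to balls about $p_j$.

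The functions $\theta_{I_j}$ subconverge to a function on $N'_\eta$. Outside a compact set it takes only the values $0$ and $1$, each on an unbounded set. After smoothing, a regular level set is a compact, two-sided, properly embedded surface that separates two unbounded sets. Its class in $H_2(N'_\eta,\partial N'_\eta;\mathbb Z/2)$ is therefore nonzero.

Compress this surface until it is $\pi_1$-injective, and let $F$ be a component with nonzero class. Spheres in $N'_\eta$ are null-homotopic, and $\pi_1$-injective discs, annuli and tori are homotopic into the boundary. So $\chi(F)<0$. Put $\Pi=\pi_1F$, and transfer $F$ to $N$ by the isometries above. ∎

**Proof of Theorem 1.3.** If the theorem fails, there are non-arithmetic manifolds $M_n$ of genus at most $g$ and finite collections of surfaces with $D_n\to\infty$. Apply Propositions 4.1 and 6.1.

The character of a finitely generated group is determined by finitely many traces. So on any finitely generated subgroup of $\Gamma$ containing $a$ and $b$, the map $\gamma\mapsto\gamma_n$ is, for most $n$, conjugation by an element of $G$ tending to $1$. Together with geometric convergence, this shows that any given ball in $N$ is isometric to a ball in $M_n$ for most $n$, and that parabolic elements remain parabolic.

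If $N$ has finite volume, then $\Gamma_n$ contains a conjugate of the arithmetic lattice $\Gamma$, a contradiction. Otherwise take $\Pi$ and $F$ from Lemma 7.1. We may assume $\Pi<\Gamma$.

*Case 1: $\Pi$ is geometrically infinite.* Conjugate $\Gamma_n$ so that it contains $\Pi$. By Theorem 2.5, a finite index subgroup $\Pi_0<\Pi$ is normalized by a finite index subgroup of $\Gamma_n$. The span of $\Pi_0^{(2)}$ over the integers of $K$ is an order in the quaternion algebra of Proposition 6.1. Its normalizer is an arithmetic lattice containing a finite index subgroup of $\Gamma_n$. So $M_n$ is arithmetic, a contradiction.

*Case 2: $\Pi$ is geometrically finite.* The $\eta$-thick part $Q$ of the convex core of $\Pi\backslash\mathbb H^3$ is compact. Choose $d$ larger than both $\operatorname{diam}Q$ and $d(F,Q)$. For any $m$, Lemma 7.1 gives copies $F_1,\dots,F_m$ of $F$ in $N$ at mutual distances greater than $3d$. For most $n$ we obtain such copies in $M_n$. They are $\pi_1$-injective and properly embedded in the manifold $\overline M_n$ obtained by removing the $\eta$-thin cusps.

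No two of the groups $\pi_1F_i$ are conjugate in $\Gamma_n$. Otherwise the two surfaces would lift to the same cover, each within distance $d$ of $Q$, and their distance in $M_n$ would be at most $3d$.

If $M_n$ is closed, the $F_i$ are therefore non-parallel, which contradicts Theorem 2.3 for large $m$. If not, double $\overline M_n$ along its boundary, and double the $F_i$ if they have boundary. The doubled manifold is closed and irreducible, and amalgamating the two splittings shows that it has genus at most $2g$. The $F_i$ are boundary-incompressible, because the boundary consists of tori and $\chi(F_i)<0$. So we obtain $m$ disjoint closed incompressible surfaces of a fixed topological type. The folding map shows that their groups are pairwise non-conjugate, so no two are parallel. This again contradicts Theorem 2.3. ∎

### 7.2. From density to a count

**Proof of Theorem 1.1.** Take distinct totally geodesic surfaces $S_1,\dots,S_m$ in $M=\Gamma\backslash\mathbb H^3$, and let $\mathcal P$ be the set of planes covering them. By Theorem 1.3, the density $D$ is bounded in terms of $g$.

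There is $R=R(g)$ with the following property. If $p$ is thick and a plane meets $B(p,1)$, then each open half-space bounded by that plane contains a point $\gamma p$ with $d(p,\gamma p)\le R$. Indeed, a sequence of counterexamples would converge to a manifold in $\mathcal C_g$ whose limit set is not $S^2$. By Lemma 2.1(2), there is an odd integer $k=k(g)$ such that at most $k$ planes of $\mathcal P$ meet $B(p,R)$.

Call a point *generic* if it lies on no plane of $\mathcal P$. For $c\in\mathbb R^m$, write $c_P=c_i$ when $P$ covers $S_i$. For generic $p$ and $q$, put
$$z(p,q)=\sum_{P\text{ separating }p\text{ from }q}c_P\,v_P^{\,k}\ \in\ \operatorname{Sym}^k\mathbb R^{3,1},$$
where $v_P$ is the unit normal vector of $P$ pointing toward $q$. Since $k$ is odd,
$$z(p,q)+z(q,p')=z(p,p'),\qquad z(\gamma p,\gamma q)=\gamma\, z(p,q).$$

Call $p$ *balanced* if $z(p,\gamma p)=0$ for all $\gamma\in\Gamma$. It suffices to check this on generators, and $\Gamma$ has $g$ generators. So if $m>g\binom{k+3}{3}$, there is $c\ne0$ for which a given generic thick point is balanced.

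Let $p$ be thick and balanced, and let $P\in\mathcal P$ meet $B(p,1)$. Then $P$ separates $p$ from some $\gamma p$ at distance at most $R$. The sum $z(p,\gamma p)$ has at most $k$ terms. The $k$-th powers of at most $k+1$ pairwise non-proportional vectors are linearly independent, so $c_P=0$. Consequently $z(p,q)=0$ for every generic $q\in B(p,1)$, and
$$z(q,\gamma q)=z(q,p)+z(p,\gamma p)+\gamma\,z(p,q)=0 .$$
So $q$ is balanced too.

The thick part of $M$ is connected, so every generic thick point is balanced. Every $S_i$ meets the thick part, by Lemma 2.1(1). Hence $c=0$, a contradiction. We conclude that $m\le g\binom{k+3}{3}$.

For the area, cover $\{\tau\le1\}$ by at most $C\operatorname{vol}(M)$ balls of radius $3$ with thick centers. Lemma 2.1(2) gives $\alpha\{\tau\le1\}\le CD\operatorname{vol}(M)$. Apply Lemma 2.1(3) to $\min(\tau,1)$ multiplied by non-increasing cutoff functions of $\tau$. This gives $\alpha\{\tau\ge1\}\le\alpha\{\tau\le1\}$. ∎

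## 8. Further questions

The non-arithmetic two-bridge knots for which [LP1, LP2] give a count all have at most one surface. Our argument gives no numerical bound.

**Question 8.1.** What is the largest number of totally geodesic surfaces in the complement of a non-arithmetic two-bridge knot? More generally, how does the best constant in Theorem 1.1 grow with $g$?

Our examples with bounded genus and large area are cyclic covers, and they all lie in one commensurability class.

**Question 8.2.** For non-arithmetic knot complements of bounded bridge number, is the area of a totally geodesic surface bounded independently of the volume?
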